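\documentclass[12pt,a4paper]{article}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Lemma}[Proposition]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\Zl}{\mathbb Z_\ell}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\Fl}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\one}{\mathbf 1}
\newcommand{\bB}{\mathbf B}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Hom}{\mathrm{Hom}}
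\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Kum}{\mathrm{Kum}}

\newcommand{\proof}{\noindent {\bf Proof: }}
\newcommand{\qed}{\hfill $\square$\medskip}

\begin{document}

\title{The cohomology complex of period domains over local fields and its monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent {\bf Abstract.}
We determine the compactly supported continuous $\ell$-adic cohomology of a $p$-adic period domain as an object of the derived category of smooth representations, together with the Galois action on this object. The reductive group and the isocrystal are arbitrary. The monodromy operator, which is invisible on the cohomology groups, is given by an explicit formula in terms of the left weak order on the Weyl group. This refines Orlik's computation of the cohomology groups and extends Dat's computation for Drinfeld's upper half space to all period domains.

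\section{Introduction}

The subject of this paper is the Galois action on the $\ell$-adic cohomology complex of a $p$-adic period domain, where $\ell\neq p$. Orlik \cite{O3} found the cohomology groups of this complex for quasi-split groups and basic isocrystals. An open subgroup of the inertia group acts trivially on them. For Drinfeld's upper half space, Dat \cite{D1} discovered that this is false on the complex itself, and that the resulting monodromy operator is the one predicted by the local Langlands correspondence. We compute the complex and its monodromy for every period domain.

A period domain \cite{RZ} is attached to a triple $(G,b,\{\mu\})$. Here $G$ is a connected reductive group over $\Qp$, the element $b$ defines an isocrystal with $G$-structure, and $\{\mu\}$ is a conjugacy class of cocharacters. The filtrations of type $\{\mu\}$ on the isocrystal form a flag variety $\Fl$, and the weakly admissible ones form an analytic open subset $\Fl^{wa}_b$. It is defined over a finite extension $E_s$ of $\Qp$ and is stable under the automorphism group $J$ of the isocrystal. Huber's continuous cohomology with compact support \cite{H1} is the cohomology of a complex $R\Gamma_c(\Fl_b^{wa},\Ql)$ in the derived category of smooth representations of $J(\Qp)$. The group $\Gamma=Gal(\overline{E}_s/E_s)$ acts on this object by automorphisms.

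For $G$ quasi-split and $b$ basic, the main theorem of \cite{O3} reads
\begin{equation}\label{orlik}
H^\ast_c(\Fl_b^{wa},\Ql)=\bigoplus_{w\in W^\mu} v^J_{P_{I_w}}(-l(w))[-2l(w)-|\Delta\setminus I_w|].
\end{equation}
The sum runs over the Kostant representatives, which are permuted by $\Gamma$, and the $v^J_{P_I}$ are generalized Steinberg representations. Our result holds without hypotheses on $G$ or $b$. It is an isomorphism
$$R\Gamma_c(\Fl_b^{wa},\Ql)\cong\bigoplus_{w\in W^\mu}C_w(-l(w))[-2l(w)]$$
in the derived category, under which the monodromy operator becomes
$$N=\sum_{w\in W^\mu}\ \sum_{a:\ s_aw<w}\beta_{w,a}.$$
The $C_w$ are finite complexes of parabolically induced representations, and $a$ runs over the simple roots of $G$. The morphism $\beta_{w,a}:C_w\to C_{s_aw}[2]$ is built from the valuation of the fundamental weight of $a$. The precise statement is Theorem \ref{main}.

For basic $b$ and semisimple $G$ we deduce the Galois representations on the Ext-groups between the complex and the $v^J_{P_I}$. We also show that $N\neq0$ unless $\Fl^{wa}_b=\Fl$. So, apart from this trivial case, the decomposition (\ref{orlik}) never lifts Galois-equivariantly to the complex. If moreover $J$ is split and simple of rank $r$, then $N^r\neq0=N^{r+1}$ for every $\mu\neq0$.

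The proof has three steps. We first extend the fundamental complex of \cite{O2}, \cite{O3} to arbitrary $b$. It expresses $R\Gamma_c$ through a diagram of Schubert varieties. Next, the divided difference operators of \cite{BGG} act on the cohomology complexes of such diagrams. They reduce each component of $N$ to a morphism from $H^2$ to $H^0$ for a diagram of full flag varieties. This morphism is finally computed by Kummer theory.

Here is how this relates to earlier work. Schneider and Stuhler \cite{SS} found the cohomology of the Drinfeld space. The Euler--Poincar\'e characteristic of period domains goes back to Kottwitz and Rapoport, see \cite{DOR}. For basic $b$ and quasi-split $G$, the groups with torsion coefficients are treated in \cite{O2} for $\ell\neq p$ and in \cite{CDHN} for $\ell=p$; see \cite{P} for duality modulo $p$. To our knowledge, the monodromy on the complex has been determined only for the Drinfeld space \cite{D1}. The argument there uses compact quotients with semistable reduction, which are not available in general. From \cite{D1} we take the formulation of the problem and the idea of splitting the complex by a Galois element. Equivariant Chern classes on such complexes appear in \cite{D2}. Our splitting requires rational coefficients, and we make no claim about the integral complex.

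Section 2 contains the notation and the statements. The fundamental complex is treated in Section 3, and the monodromy is computed in Section 4. Section 5 deals with basic isocrystals.

\section{Notation and the main result}

Let $\ell\neq p$ be a prime, and let $K_0$ be the completed maximal unramified extension of $\Qp$. Let $G$ be a connected reductive group over $\Qp$ and $b\in G(K_0)$. After $\sigma$-conjugation, $b$ is decent for some integer $s$ (\cite{RZ} 1.8). The slope homomorphism $\nu$ is then defined over $\Q_{p^s}$, and over this field $J$ is the centralizer of $\nu$ in $G$. Let $E_s$ be the composite of $\Q_{p^s}$ and the field of definition of $\{\mu\}$, and put $\Gamma=Gal(\overline{\Q}_p/E_s)$. We assume that $\Fl_b^{wa}$ is non-empty. Cohomology is taken over $\Cp$ unless another field is named. We use the same letter for a subgroup of $J$ and for its group of $\Qp$-points. By $D^b(J)$ we mean the bounded derived category of smooth $\Ql$-representations of $J$.

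Let $S$ be a maximal $\Qp$-split torus of $J$, and $P_0\supset S$ a minimal parabolic subgroup of $J$. Let $\Delta$ be the set of relative simple roots and $W_J$ the relative Weyl group. For $I\subset\Delta$ we have the standard parabolic subgroup $P_I$, with $P_\emptyset=P_0$ and $P_\Delta=J$. Put
$$i^J_P=C^\infty(J/P,\Ql),\qquad v^J_P=i^J_P\Big/\sum_{P\subsetneq P'}i^J_{P'}.$$

Choose a maximal torus $T\supset S$ of $J$ and a Borel subgroup $B\supset T$ of $G$ over $\overline\Q_p$. Let $\Pi$ be the set of simple roots of $G$ and $W$ the Weyl group. For $a\in\Pi$ let $s_a$ be the reflection and $\varpi_a$ the fundamental weight, taken in the $\Q$-span of the roots. We take $\mu\in X_\ast(T)$ dominant and let $W^\mu$ be the set of minimal representatives of $W/W_\mu$. The group $\Gamma$ acts on $\Pi$ and on $W^\mu$. We fix an invariant inner product $(\;,\;)$ on $G$ as in \cite{T}. The dominant $W$-conjugate of $\lambda\in X_\ast(T)_\R$ is denoted by $\lambda^+$.

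Let $\fa=X_\ast(S\cap G_{der})_\R$, and let $\fa^+\subset\fa$ be the closed cone on which all $\alpha\in\Delta$ are non-negative. We fix a rational simplicial fan $\cS$ with support $\fa^+$, each cone of which lies in a closed Weyl chamber of $G$. On each ray we choose a non-zero element of $X_\ast(S)$, called its vertex, and we order the vertices. For $\tau\in\cS$ put
$$I(\tau)=\{\alpha\in\Delta;\ \alpha|_\tau=0\},\qquad P_\tau=P_{I(\tau)},\qquad Q_\tau=\bigcap_{\lambda\text{ vertex of }\tau}P(\lambda).$$
Here $P(\lambda)\subset G$ is the parabolic subgroup defined by $\lambda$. Thus $Q_\tau$ is a parabolic subgroup of $G$ over $E_s$ containing $P_\tau$. For $\tau=0$ we get $P_\tau=J$ and $Q_\tau=G$.

For $w\in W^\mu$, let $\cS(w)$ be the subfan of those cones all of whose vertices $\lambda$ satisfy
$$(w\mu,\lambda^+)>(\nu,\lambda).$$
It depends only on the $\Gamma$-orbit of $w$. Define a complex $C_w$ by
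$$C_w^k=\bigoplus_{\tau\in\cS(w),\ \dim\tau=k}i^J_{P_\tau}\qquad(k\geq0).$$
Its differential is the alternating sum of the inclusions attached to the faces of codimension one.

For $a\in\Pi$, let $\cS_a$ be the subfan of those cones all of whose vertices satisfy $\langle a,\lambda^+\rangle=0$. Put $\cS^a=\cS\setminus\cS_a$. For $\tau\in\cS^a$, the group $Q_\tau$ lies in a unique maximal parabolic subgroup of type $a$, and a multiple of $\varpi_a$ is a character of the latter. With the normalization $\ord(p)=1$ we obtain homomorphisms
$$\ord_a=\ord\circ\varpi_a:P_\tau\longrightarrow\Q\qquad(\tau\in\cS^a),$$
which are compatible with passage to a larger cone. Let $C_{w,a}\subset C_w$ be the subcomplex formed by the cones in $\cS^a$. By inducing the two-dimensional representations $\left(\begin{smallmatrix}1&\ord_a\\0&1\end{smallmatrix}\right)$ we get an extension of $C_{w,a}$ by itself, hence a morphism $\ord_a:C_{w,a}\to C_{w,a}[1]$ in $D^b(J)$.

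Now let $w'=s_aw<w$. Then $w'\in W^\mu$, and $w'\mu-w\mu$ is a positive multiple of $a^\vee$. Therefore $\cS(w)\subset\cS(w')$ and $\cS(w)\cap\cS_a=\cS(w')\cap\cS_a$. We define $\beta_{w,a}$ to be the composite
$$C_w\to C_w/C_{w,a}=C_{w'}/C_{w',a}\to C_{w',a}[1]\xrightarrow{\ \ord_a\ }C_{w',a}[2]\to C_{w'}[2],$$
in which the second arrow is the connecting morphism.

Finally, fix a compatible system of $\ell$-power roots of $p$, and let $t:\Gamma\to\Zl(1)$ be its Kummer cocycle.

\begin{Theorem}\label{main}
Let $(G,b,\{\mu\})$ be any triple with $\Fl^{wa}_b\neq\emptyset$. There is an isomorphism in $D^b(J)$
$$R\Gamma_c(\Fl_b^{wa},\Ql)\;\cong\; C:=\bigoplus_{w\in W^\mu}C_w(-l(w))[-2l(w)]$$
under which each $\gamma\in\Gamma$ acts as $\exp(t(\gamma)N)\circ\gamma_0$. Here $\gamma_0$ permutes the summands and acts on the Tate twists, and
$$N=\sum_{w\in W^\mu}\ \sum_{a\in\Pi,\ s_aw<w}\beta_{w,a}\ :\ C\longrightarrow C(-1).$$
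\end{Theorem}

\begin{Corollary}\label{groups}
We have $N^{\dim\fa+1}=0$. The operator $N$ is zero on cohomology, so that as representations of $J\times\Gamma$
$$H^n_c(\Fl_b^{wa},\Ql)=\bigoplus_{w\in W^\mu}H^{n-2l(w)}(C_w)(-l(w)).$$
\end{Corollary}

Suppose that $b$ is basic. Then we take $B\subset P_0$, and we take for $\cS$ the set of faces of $\fa^+$. This cone is spanned by the basis $(\omega_\alpha)$ dual to $\Delta$. Put
$$I_w=\{\alpha\in\Delta;\ (w\mu,\omega_\alpha)\leq(\nu,\omega_\alpha)\}.$$
Then $C_w$ is the standard resolution of $v^J_{P_{I_w}}[-|\Delta\setminus I_w|]$, see \cite{O1}. Hence Corollary \ref{groups} contains (\ref{orlik}).

If $w'=s_aw<w$, then $I_{w'}\subset I_w$, and the only possible element of $I_w\setminus I_{w'}$ is the restriction of $a$ to $S$. We call $w\to w'$ a \emph{jump with label $\alpha$} if $I_w\setminus I_{w'}=\{\alpha\}$. The period domain does not change when $G$ is replaced by its adjoint group, so we state the next result for semisimple groups.

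\begin{Theorem}\label{basic}
Let $G$ be semisimple and $b$ basic. Fix a basis of $\Ql(1)$.
\begin{enumerate}
\item[(i)] If $w\to w'=s_aw$ is a jump, then $\beta_{w,a}$ generates $\Ext^1_J(v^J_{P_{I_w}},v^J_{P_{I_{w'}}})$. Otherwise $\beta_{w,a}=0$.
\item[(ii)] Let $I\subset\Delta$. Each $w\in W^\mu$ contributes a line $\Ql(l(w))$ to
$$\bigoplus_n\Hom_{D^b(J)}\big(R\Gamma_c(\Fl_b^{wa},\Ql),v^J_{P_I}[n]\big),$$
in degree $n=2|I_w\setminus I|-2l(w)-|\Delta\setminus I|$. These lines have generators $e_w$ such that $e_{w'}\circ N=\sum e_w$, where the sum runs over the jumps $w\to w'$ whose label is not in $I$.
\item[(iii)] We have $N^k\neq0$ if and only if there is a chain of $k$ consecutive jumps. In particular, $N=0$ if and only if $\Fl^{wa}_b=\Fl$.
\item[(iv)] Let $J$ be split, and let $r$ be the sum of the ranks of those simple factors on which $\mu$ is non-trivial. Then $N^r\neq0$ and $N^{r+1}=0$.
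\end{enumerate}
\end{Theorem}

\noindent{\bf Examples:} For the Drinfeld space, $W^\mu$ is a single chain of jumps. So $N$ has one Jordan block for the Steinberg representation, as in \cite{D1}. For $G=PGL_4$, $b=1$ and the Grassmannian of planes, the blocks for the Steinberg representation have sizes $4,1,1$. The exterior square of its Langlands parameter has blocks of sizes $5,1$. Thus the obvious generalization of Dat's realization of the Langlands correspondence fails.

\section{The fundamental complex}

We work with Berkovich spaces and write $|M|$ for the topological space underlying $M$. Let a locally pro-$p$ group $H$ act continuously on $M$ in the sense of \cite{B} \S6. An equivariant sheaf is \emph{smooth} if each of its local sections is locally fixed by an open subgroup. We use the following formalism, which is due to Berkovich and is set out in \cite{D1} Appendix B.

The smooth \'etale sheaves form a Grothendieck category. The derived functor of $\Gamma_c$ takes values in complexes of smooth representations, and it computes the usual cohomology. On a flag variety, the derived limit of $(\Z/\ell^n)_n$ in the category of smooth sheaves becomes the ordinary derived limit when the action is forgotten. (The point is that a pro-$p$ group which acts trivially on the finite groups $H^\ast(V,\Z/\ell)$, for $V$ compact, acts trivially on all $H^\ast(V,\Z/\ell^n)$.) By definition,
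$$R\Gamma_c(\Fl_b^{wa},\Ql)=R\Gamma_c\big(\Fl_b^{wa},R\varprojlim\Z/\ell^n\big)\otimes_{\Zl}\Ql .$$
To keep track of the Galois action, we let $\Gamma$, or an open subgroup of it, act as a discrete group on all sheaves and resolutions.

Let $y\in|\Fl|$ and $\lambda\in X_\ast(T)_\R$. Choose a Borel subgroup containing $T$ for which $\lambda$ is dominant, and let $w\in W^\mu$ be the position of $y$ relative to it. Put
$$f_y(\lambda)=(w\mu,\lambda^+)-(\nu,\lambda).$$
By Mumford's formula, the first term is the minimum of finitely many linear forms in $\lambda$, given by the weights of the non-zero Pl\"ucker coordinates of $y$. So $f_y$ is well defined, concave, and linear on each Weyl chamber. For $\lambda\in X_\ast(S)$, the condition $f_y(\lambda)>0$ defines a closed $P(\lambda)$-stable subvariety $Y_\lambda\subset\Fl$ over $E_s$.

By Totaro's theorem (\cite{T}, see also \cite{DOR} Theorem 9.7.3), the complement of $\Fl_b^{wa}$ is the union of the $gY_\lambda$ with $g\in J$ and $\lambda\in X_\ast(S)$. As $\Fl^{wa}_b$ is non-empty, $f_y$ is invariant under translation by those cocharacters of $S$ which are central in $G$. It is therefore enough to take $\lambda\in\fa^+$.

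For $\tau\in\cS$ let $Y_\tau$ be the intersection of the $Y_\lambda$ over the vertices of $\tau$, with $Y_\tau=\Fl$ for $\tau=0$. With respect to any Borel subgroup of $Q_\tau$, the variety $Y_\tau$ is the union of the Schubert cells indexed by those $w$ for which $\tau\in\cS(w)$. Let $q_\tau$ be the projection onto $|\Fl|$ from the compact space
$$\{(gP_\tau,y)\in J/P_\tau\times|\Fl|;\ y\in g|Y_\tau|\}=J\times^{P_\tau}|Y_\tau|.$$
The \emph{fundamental complex} $\cA^\bullet$ is the complex of sheaves on $|\Fl|$ with terms $\cA^k=\bigoplus_{\dim\tau=k}q_{\tau\ast}\Zl$ and the simplicial differential. Here $\Zl$ denotes the constant sheaf.

\begin{Proposition}\label{acyclic}
The complex $\cA^\bullet$ is a resolution of the extension by zero of the constant sheaf $\Zl$ on $|\Fl^{wa}_b|$.
\end{Proposition}

\proof The stalk $\cA^k_y$ consists of the locally constant functions on the set of pairs $(\tau,gP_\tau)$ with $\dim\tau=k$ and $y\in gY_\tau$. For weakly admissible $y$ only $\tau=0$ occurs. For all other $y$ we must show that $\cA_y^\bullet$ is acyclic. After translating $y$ by an element of $J$, we may assume that $y\in Y_{\lambda_0}$ for some $\lambda_0$ in the interior of $\fa^+$.

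For $u\in W_J$ put $D(u)=\{\alpha\in\Delta;\ u\alpha<0\}$ and $O_u=P_0uP_0/P_0$. The $P_0$-orbits in $J/P_\tau$ are the homeomorphic images of the $O_u$ with $D(u)\cap I(\tau)=\emptyset$. A total order on $W_J$ refining the length therefore defines a filtration of $\cA^\bullet_y$ by supports. The graded piece for $u$ is obtained by applying the exact functor $\Gamma_c(O_u,-)$ to a complex of sheaves. The stalk of this complex at $gP_0$, $g\in P_0u$, is the cochain complex on the set
\begin{equation}\label{piece}
\{\tau\in\cS;\ D(u)\cap I(\tau)=\emptyset,\ f>0\text{ on the vertices of }\tau\},\qquad f=f_{g^{-1}y}.
\end{equation}
It suffices to show that this finite complex is acyclic.

Let $U$ be the convex set $\fa^+\cap\{f>0\}$. Let $U'\subset U$ be the subset on which some $\alpha\in D(u)$ vanishes. Since $f$ is linear on each cone of $\cS$, we can retract $U$ and $U'$ by shrinking to zero the coordinates of the vertices with $f\leq0$. So (\ref{piece}) computes, up to a shift, the reduced cohomology of $U$ if $u=1$, and the cohomology of the pair $(U,U')$ if $u\neq1$.

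Put $\lambda_1=u^{-1}\lambda_0$. As $Y_{\lambda_0}$ is stable under $P_0$, we have $g^{-1}y\in Y_{\lambda_1}$, that is, $f(\lambda_1)>0$. If $u=1$, then $U$ is non-empty and hence contractible. If $u\neq1$, then $\alpha(\lambda_1)$ is negative for $\alpha\in D(u)$ and positive for the other $\alpha\in\Delta$. Move each point of $U$ along the segment towards $\lambda_1$ until some $\alpha\in D(u)$ vanishes. By concavity it stays in $U$. This is a deformation retraction of $U$ onto $U'$. \qed

A \emph{coefficient system} is a family of smooth representations $M_\tau$ of $P_\tau$, $\tau\in\cS$, together with transitive $P_{\tau'}$-linear maps $M_\tau\to M_{\tau'}$ for $\tau\subset\tau'$. Let $\cC$ be the abelian category of coefficient systems over $\Ql$. In intermediate steps we also use coefficient systems over $\Z$ and $\Zl$. The formula
$$\Phi(M)^k=\bigoplus_{\dim\tau=k}\Ind_{P_\tau}^JM_\tau$$
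defines an exact functor from $\cC$ to complexes, and hence a functor $\Phi:D^b(\cC)\to D^b(J)$. If $\cS'$ is a subfan or a difference of two subfans, then $\one_{\cS'}$ denotes the system which is constant equal to $\Ql$ on $\cS'$ and zero elsewhere. We write $\one=\one_\cS$. Thus $C_w=\Phi(\one_{\cS(w)})$.

Let $\Gamma'\subset\Gamma$ be the kernel of the action on $\Pi$, and let $E'$ be its fixed field. All flag varieties of $G$ are defined over $E'$. By a \emph{diagram} $\bZ$ we mean a family of closed, possibly empty, $E'$-subvarieties $Z_\tau$ of one of these flag varieties, such that $Z_\tau$ is stable under $Q_\tau$ and $Z_{\tau'}\subset Z_\tau$ for $\tau\subset\tau'$. A sheaf on $\bZ$ is a family of smooth $P_\tau$-equivariant \'etale sheaves $F_\tau$ on the analytic spaces $Z_{\tau,\Cp}$, with transitive equivariant maps $F_\tau|_{Z_{\tau'}}\to F_{\tau'}$. Its global sections form a coefficient system. Put
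$$R(\bZ)=\big(R\varprojlim R\Gamma(\bZ,\Z/\ell^n)\big)\otimes_{\Zl}\Ql\ \in D^b(\cC).$$
This object carries an action of $\Gamma'$. It is contravariant for inclusions of diagrams and for projections between flag varieties. Evaluation at $\tau$ has an exact left adjoint, so it preserves injectives. Hence $H^n(R(\bZ))_\tau$ is the $\ell$-adic cohomology $H^n(Z_\tau,\Ql)$ of the projective variety $Z_\tau$. The group $P_\tau$ acts trivially on it because $Q_\tau$ is connected.

The diagram $\bY=(Y_\tau)$ is defined over $E_s$, so all of $\Gamma$ acts on $R(\bY)$. Let $\sigma_w\in H^{2l(w)}(\Fl,\Ql(l(w)))$ be the basis dual to the Schubert varieties. It is permuted by $\Gamma$. The cell decomposition of $Y_\tau$ shows that $R(\bY)$ has no odd cohomology and that
\begin{equation}\label{cohY}
H^{2k}(R(\bY))=\bigoplus_{l(w)=k}\one_{\cS(w)}(-k)\cdot\sigma_w .
\end{equation}

\begin{Proposition}\label{reduction}
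There is a $\Gamma$-equivariant isomorphism $R\Gamma_c(\Fl_b^{wa},\Ql)\cong\Phi(R(\bY))$ in $D^b(J)$.
\end{Proposition}

\proof Take an injective resolution of the projective system $(\Z/\ell^n)_n$ of smooth sheaves on $\Fl$. Let $\cK^\bullet$ be the direct image on $|\Fl|$ of its smooth limit. The $\cK^j$ are injective smooth sheaves on $|\Fl|$, and $\Gamma_c(|\Fl_b^{wa}|,\cK^\bullet)\otimes\Ql$ represents $R\Gamma_c(\Fl_b^{wa},\Ql)$.

Let $\mathcal R$ be the sheaf of those $\Zl$-valued functions on $|\Fl|$, not necessarily continuous, which are locally invariant under an open subgroup of $J$. It has partitions of unity, and every smooth sheaf $F$ embeds in $F\otimes\mathcal R$. So $\cK^j$ is a direct summand of an $\mathcal R$-module, and its tensor product with any sheaf is soft. The stalks of $\cA^k$ are flat. Proposition \ref{acyclic} therefore gives a quasi-isomorphism
$$\Gamma_c(|\Fl_b^{wa}|,\cK^\bullet)\longrightarrow \mathrm{Tot}\,\Gamma(|\Fl|,\cA^\bullet\otimes\cK^\bullet).$$
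By the projection formula and the smoothness of $\cK^j$ we have
$$\Gamma(|\Fl|,q_{\tau\ast}\Zl\otimes\cK^j)=\Gamma(J\times^{P_\tau}|Y_\tau|,q_\tau^\ast\cK^j)=\Ind_{P_\tau}^J\Gamma(|Y_\tau|,\cK^j).$$
So the target is obtained by applying $\Phi$ to the complex of coefficient systems $\tau\mapsto\Gamma(|Y_\tau|,\cK^\bullet)$.

Restrict our resolution to $\bY$ and map it to an injective resolution there. This yields a $\Gamma$-equivariant morphism from that complex to $R(\bY)$. On cohomology at $\tau$ it comes from the map
$$\varinjlim_VH^\ast(V,\Zl)\longrightarrow H^\ast(Y_\tau,\Zl),$$
where $V$ runs over the neighbourhoods of $Y_\tau$. By \cite{H2} Theorem 3.6, all sufficiently small tubular neighbourhoods of $Y_\tau$ have the same cohomology with coefficients in $\Z/\ell$ as $Y_\tau$. The same then holds for $\Z/\ell^n$ and for $\Zl$. Hence the map is bijective. \qed

\section{The computation}

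Let $\chi$ be the $\ell$-adic cyclotomic character. Consider the homomorphism
$$\Gamma\longrightarrow\big(\Zl(1)\rtimes\Zl^\times\big)\times\mathrm{Aut}(\Pi),\qquad\gamma\mapsto(t(\gamma),\chi(\gamma),\gamma|_\Pi).$$
Its image $\overline\Gamma$ is open. Its kernel has pro-order prime to $\ell$, since $E_s(\mu_{\ell^\infty},p^{1/\ell^\infty})$ exhausts the $\ell$-parts of the residue degree and of the ramification. We fix $\varphi\in\Gamma'$ such that $t(\varphi)=0$ and $q=\chi(\varphi)$ is an integer greater than $1$. We put $\Gamma''=\Gamma'\cap\ker\chi$.

An object $R$ of $D^b(\cC)$ with an action of $\Gamma'$ is \emph{of Tate type} if it has no odd cohomology and $\Gamma'$ acts on $H^{2k}(R)$ by $\chi^{-k}$. In this case the endomorphism $\prod_k(\varphi-q^{-k})$, with $k$ running over the degrees that occur, is zero on cohomology and hence nilpotent. The associated idempotents give a unique $\varphi$-equivariant isomorphism
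$$R\cong\bigoplus_kH^{2k}(R)[-2k]$$
inducing the identity on cohomology. We say that an endomorphism has degree $j$ if it lowers $k$ by $j$. Only degrees $j\geq0$ occur, and conjugation by $\varphi$ is multiplication by $q^j$ in degree $j$.

For $\iota\in\Gamma''$ we denote by $n(\iota)$ the component of degree $1$ of the action of $\iota$. A $\Gamma'$-equivariant morphism between objects of Tate type respects the decompositions. So it is determined by its effect on cohomology, and it commutes with $n(\iota)$.

\begin{Lemma}\label{exp}
Let $N:R(\bY)\to R(\bY)(-1)$ satisfy $n(\iota)=t(\iota)N$ for all $\iota\in\Gamma''$. Then each $\gamma\in\Gamma$ acts on $R(\bY)$ as $\exp(t(\gamma)N)\circ\gamma_0$, where $\gamma_0$ is the direct sum of its actions on the cohomology objects.
\end{Lemma}

\proof Let $H$ be the kernel of $\Gamma\to\overline\Gamma$. It has pro-order prime to $\ell$ and acts trivially on the groups $H^\ast(Y_\tau,\Z/\ell^n)$. By the Hochschild--Serre spectral sequence, $R(\bY)$ can be computed over the completion of the fixed field of $H$. Hence the action on $R(\bY)$ factors through $\overline\Gamma$.

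An element $\iota\in\Gamma''$ acts unipotently, and $\varphi\iota\varphi^{-1}=\iota^q$ in $\overline\Gamma$. So conjugation by $\varphi$ multiplies $\log\iota$ by $q$. Thus $\log\iota$ has degree $1$, and $\iota=\exp(t(\iota)N)$.

For arbitrary $\gamma$, the commutator $\iota=\gamma\varphi\gamma^{-1}\varphi^{-1}$ lies in $\Gamma''$, and $t(\iota)=(1-q)t(\gamma)$. On $R(\bY)$ we get
$$\gamma\varphi\gamma^{-1}=\exp\big((1-q)t(\gamma)N\big)\,\varphi=\exp(t(\gamma)N)\,\varphi\,\exp(-t(\gamma)N).$$
So $\exp(-t(\gamma)N)\circ\gamma$ commutes with $\varphi$. It therefore equals $\gamma_0$. \qed

We shall need Kummer theory on a diagram. The sheaf $\mathcal O^\times$ is not smooth, so we replace it by
$$\cU=\mathcal O^\times/\{f;\ |f-1|<1\}.$$
This sheaf is smooth by the continuity of the action. We have divided by a uniquely $\ell$-divisible subsheaf, so the sequences $0\to\mu_{\ell^n}\to\cU\to\cU\to0$ are exact. For a complex $A$ put $\widehat A=R\varprojlim(A\otimes^L\Z/\ell^n)$. Then
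$$R(\bZ)(1)=\widehat{R\Gamma(\bZ,\cU)}[-1]\otimes\Ql .$$
A $G$-equivariant line bundle $L$ over $E'$ defines a smooth $\cU$-torsor, that is, an extension
\begin{equation}\label{torsor}
0\longrightarrow\cU\longrightarrow\cE_L\longrightarrow\Z\longrightarrow0
\end{equation}
of sheaves on $\bZ$. Its class gives a $\Gamma'$-equivariant morphism $R(\bZ)\to R(\bZ)(1)[2]$, which induces the cup product with $c_1(L)$ on cohomology.

Let $\cB$ be the variety of Borel subgroups of $G$. Let $\bB$ be the diagram of the subvarieties $\cB_\tau$ of Borel subgroups contained in $Q_\tau$. Then $R(\bB)$ is of Tate type, with
$$H^0(R(\bB))=\one,\qquad H^2(R(\bB))=\bigoplus_{a\in\Pi}\one_{\cS_a}(-1)\cdot\sigma_{s_a}.$$
Define $\eta_a\in\Ext^2_\cC(\one_{\cS_a},\one)$ as the composite
$$\one_{\cS_a}\longrightarrow\one_{\cS^a}[1]\xrightarrow{\ \ord_a\ }\one_{\cS^a}[2]\longrightarrow\one[2].$$
The first arrow is the class of $0\to\one_{\cS^a}\to\one\to\one_{\cS_a}\to0$.

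\begin{Proposition}\label{kummer}
There is a sign $\varepsilon$, independent of $a$, such that for all $\iota\in\Gamma''$ the restriction of $n(\iota)$ to the summand $\one_{\cS_a}(-1)[-2]$ of $R(\bB)$ equals $\varepsilon\,t(\iota)\eta_a$.
\end{Proposition}

\proof All signs below depend only on conventions. Choose $m>0$ so divisible that $m\varpi_a$ lies in the root lattice and maps each $P_\tau$, $\tau\in\cS^a$, into $p^\Z(1+\mathfrak m_{E'})$. Let $L$ be the $G_{ad}$-equivariant line bundle on $\cB$ with $c_1(L)=m\sigma_{s_a}$.

Let $Q$ be a maximal parabolic subgroup of type $a$ over $E'$. The bundle $L$ is trivial on the variety of Borel subgroups of $Q$, and $Q$ acts on its sections by $-m\varpi_a$. Choose a generating section over $E'$ for each such $Q$. By restriction we obtain compatible generators $e$ of $L|_{\cB_\tau}$ for all $\tau\in\cS^a$.

Define a coefficient system $M$ over $\Z$ by
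$$M_\tau=\Z\,[p]\quad(\tau\in\cS_a),\qquad M_\tau=\Z\,[p]\oplus\Z\,e\quad(\tau\in\cS^a),$$
where $[p]$ is a fixed vector and $ge=e-m\,\ord_a(g)[p]$. The map $M\to\Z$ with $[p]\mapsto0$ and $e\mapsto1$ gives an exact sequence
\begin{equation}\label{yoneda}
0\longrightarrow\one\longrightarrow M\otimes\Ql\longrightarrow\one\longrightarrow\one_{\cS_a}\longrightarrow0 ,
\end{equation}
whose class is $\pm m\eta_a$.

Send $[p]$ to the constant function $p$, and send $e$ to the chosen section. This maps the complex $[M\to\Z]$, placed in degrees $0$ and $1$, to the global sections of the resolution $[\cE_L\to\Z]$ of $\cU$. The constant system $D=\Cp^\times/(1+\mathfrak m_{\Cp})$ also maps to the global sections of $\cU$. The two maps agree on $\Z\,[p]=p^\Z$ and commute with $\Gamma'$. Hence they define a morphism from the homotopy pushout of
$$D\longleftarrow\Z\,[p]\longrightarrow[M\to\Z]$$
to $R\Gamma(\bB,\cU)$, in the derived category of coefficient systems with $\Gamma'$-action.

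We now complete. Let $\Kum$ be the $\ell$-adic Tate module of $D/p^\Z$. It is an extension of $\Zl$ by $\Zl(1)$. The chosen roots of $p$ give a lift $\kappa\in\Kum$ of $1$ with $\gamma\kappa=\kappa+t(\gamma)$. We have $\widehat D=\Zl(1)[1]$, and the morphism $\widehat{\Z\,[p]}\to\widehat D$ is, up to sign, the class of $\Kum$. So we obtain a $\Gamma'$-equivariant morphism
$$\Xi:=\big[\Kum\otimes\Ql\longrightarrow M\otimes\Ql\longrightarrow\one\big]\longrightarrow R(\bB)(1).$$
The complex $\Xi$ sits in degrees $0,1,2$. Its first map kills $\Ql(1)$ and sends $\kappa$ to $[p]$. On $H^0=\Ql(1)$ the morphism is $\pm1$. On $H^2(\Xi)=\one_{\cS_a}$ it sends $1$ to $\pm c_1(L)=\pm m\sigma_{s_a}$, by (\ref{torsor}).

The object $\Xi(-1)$ is of Tate type. Since $t(\varphi)=0$, the decomposition under $\varphi$ is
$$\Xi=\Ql(1)\ \oplus\ [\Ql\kappa\to M\otimes\Ql\to\one].$$
The endomorphism $\iota-1$ sends $\kappa$ to $t(\iota)$ and is zero on $\Ql(1)$ and in degrees $1$ and $2$. As a morphism $\one_{\cS_a}[-2]\to\Ql(1)$ it is thus $\pm t(\iota)$ times the class of (\ref{yoneda}). Dividing by $m$ gives the claim. \qed

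For $w'\in W^\mu$, let $\bB_{w'}$ be the diagram which agrees with $\bB$ on $\cS(w')$ and is empty elsewhere. Restriction identifies $R(\bB_{w'})$ with $R(\bB)\otimes\one_{\cS(w')}$.

\begin{Proposition}\label{demazure}
Let $w'\in W^\mu$ have length $k$. There is a $\Gamma'$-equivariant morphism
$$\partial:R(\bY)\longrightarrow R(\bB_{w'})(-k)[-2k]$$
which on cohomology sends $\sigma_w$ to $\sigma_{ww'^{-1}}$ if $l(ww'^{-1})=l(w)-k$, and to $0$ otherwise.
\end{Proposition}

\proof For a simple reflection $s$ let $\pi_s$ be the corresponding $\mathbb P^1$-fibration of $\cB$. For a diagram $\bZ$ in $\cB$ put $\bZ s=\pi_s^{-1}\pi_s\bZ$. Let $c$ be half the first Chern class of the relative tangent bundle of $\pi_s$. The morphism
$$(\pi_s^\ast,\ c\cup\pi_s^\ast):R(\pi_s\bZ)\oplus R(\pi_s\bZ)(-1)[-2]\longrightarrow R(\bZ s)$$
is an isomorphism, as one checks on cohomology. Compose its inverse with the second projection and with the pull-back to $\bZ$. We get a $\Gamma'$-equivariant morphism
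$$\partial_s:R(\bZ s)\longrightarrow R(\bZ)(-1)[-2].$$
On classes coming from $\cB$ it induces $\pi_s^\ast\pi_{s\ast}$. By \cite{BGG}, this operator sends $\sigma_v$ to $\sigma_{vs}$ if $vs<v$, and to $0$ otherwise.

Let $w'=s_1\cdots s_k$ be a reduced expression and let $\tau\in\cS(w')$. The variety $\cB_\tau s_1\cdots s_k$ consists of the Borel subgroups in relative position $\leq w'$ to some Borel subgroup of $Q_\tau$. So the projection $\cB\to\Fl$ maps the diagram $\bB_{w'}s_1\cdots s_k$ into $\bY$. It pulls $\sigma_w$ back to $\sigma_w$. We define $\partial$ as this pull-back followed by $\partial_{s_1}\circ\cdots\circ\partial_{s_k}$. \qed

\noindent{\bf Proof of Theorem \ref{main}:} By (\ref{cohY}), the object $R(\bY)$ is of Tate type, and
$$R(\bY)\cong\bigoplus_{w\in W^\mu}\one_{\cS(w)}(-l(w))[-2l(w)].$$
Let $l(w')=k$ and $l(w)=k+1$. We compute the component of $n(\iota)$ from $w$ to $w'$ by means of the relation $\partial\circ n(\iota)=n(\iota)\circ\partial$.

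On $H^{2k}$, the morphism $\partial$ is the projection onto the summand $w'$. On the summand $w$ of $H^{2k+2}$ it vanishes unless $w=s_aw'$ for some $a\in\Pi$. In that case it is the natural map $\one_{\cS(w)}\to\one_{\cS(w')\cap\cS_a}$. By Proposition \ref{kummer}, the component in question is therefore zero in the first case. In the second case it is $\varepsilon t(\iota)$ times
\begin{equation}\label{comp}
\one_{\cS(w)}\longrightarrow\one_{\cS_a}\otimes\one_{\cS(w')}\xrightarrow{\ \eta_a\otimes1\ }\one_{\cS(w')}[2].
\end{equation}
Up to a universal sign, $\Phi$ transforms (\ref{comp}) into $\beta_{w,a}$. We now apply Lemma \ref{exp} and Proposition \ref{reduction}. This proves the theorem with $\pm N$ in place of $N$. A minus sign is removed by multiplying the summand $w$ by $(-1)^{l(w)}$. \qed

\noindent{\bf Proof of Corollary \ref{groups}:} Filter all complexes by the dimension of the cones. The connecting morphism in the definition of $\beta_{w,a}$ is induced by the differential, so it raises the filtration by one. The other three morphisms respect it. Hence $N^{\dim\fa+1}=0$.

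Choose a compact open subgroup $J_0$ with $J=J_0P_0$. The homomorphism $\ord_a$ vanishes on $J_0\cap P_\tau$. By restricting functions to $J_0$, we see that the self-extension of $C_{w',a}$ splits as a complex of vector spaces. So $\beta_{w,a}$ is zero on cohomology. \qed

\section{The basic case}

In this section $G$ is semisimple and $b$ is basic. We identify a cone with the subset $K\subset\Delta$ which indexes its vertices. We write $\one_K$ for the constant system on the subsets of $K$, and we put $C_K=\Phi(\one_K)$ and $i_K=i^J_{P_{\Delta\setminus K}}$. Then $C_K\cong v^J_{P_{\Delta\setminus K}}[-|K|]$ and $C_w=C_{\Delta\setminus I_w}$.

If $a\in\Pi$ is trivial on $S$, then $\cS^a$ is empty. The roots $a$ which restrict to a given $\alpha\in\Delta$ are conjugate under $Gal(\overline\Q_p/\Qp)$. They all give the same set $\cS^a=\{K;\ \alpha\in K\}$ and the same homomorphism $\ord_a$. So we may write $\ord_\alpha$ and $\eta_\alpha$.

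We use two results of \cite{O1} (see also \cite{D1} for split groups).
\begin{enumerate}
\item[(a)] $\Ext^\ast_J(i_K,i_L)$ vanishes unless $K\subset L$. If $K\subset L$, it is the cohomology of $P_{\Delta\setminus L}$, which is the exterior algebra $\Lambda_L$ on the classes $\ord_\alpha$, $\alpha\in L$.
\item[(b)] $\Ext^n_J(v^J_{P_I},v^J_{P_{I'}})$ is a line for $n=|I\cup I'|-|I\cap I'|$, and it is zero for all other $n$.
\end{enumerate}
The identification in (a) may be taken to be induction of a class, composed with the inclusion $i_K\subset i_L$. Indeed, this map is injective by Shapiro's lemma. Statement (b) says that $\Hom(C_K,C_L[n])$ is a line for $n=2|L\setminus K|$ and is zero otherwise.

For $A=L\setminus K$, let $\beta_{K,L}:C_K\to C_L[2|A|]$ be the image under $\Phi$ of
$$\one_K\longrightarrow\one_{K\cap L}=\Big(\bigotimes_{\alpha\in A}\one_{\Delta\setminus\{\alpha\}}\Big)\otimes\one_L\xrightarrow{\ (\otimes\eta_\alpha)\otimes1\ }\one_L[2|A|].$$
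The $\eta_\alpha$ have even degree, so the order of the factors does not matter. For $\alpha\notin K$ we have
\begin{equation}\label{product}
\beta_{K\cup\{\alpha\},L}\circ\beta_{K,K\cup\{\alpha\}}=\begin{cases}\beta_{K,L}&\text{if }\alpha\in L,\\ 0&\text{if }\alpha\notin L.\end{cases}
\end{equation}
The first case follows from the functoriality of the tensor product. The second follows from (b) for reasons of degree.

\begin{Lemma}\label{nonzero}
The morphism $\beta_{K,L}$ is non-zero.
\end{Lemma}

\proof The kernel of $C_K\to C_{K\cap L}$ has only terms $i_{K'}$ with $K'\not\subset L$. By (a) it has no non-zero morphisms to shifts of $C_L$. So we may assume that $K\subset L$.

Compose $\beta_{K,L}$ with the inclusion $i_K[-|K|]\to C_K$. On this term, the connecting morphisms in the $\eta_\alpha$ induce the inclusion $i_K\subset i_L$, up to sign. Hence the composite is, up to sign, the image of $\bigwedge_{\alpha\in A}\ord_\alpha\in\Ext^{|A|}_J(i_K,i_L)$ under $i_L[-|L|]\to C_L$.

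By (a), the spectral sequence for $\Ext^\ast_J(i_K,C_L)$ has first page $\bigoplus_{K\subset L'\subset L}\Lambda_{L'}$. Its cohomology is concentrated at $L'=L$, where it has as a basis the monomials divisible by $\bigwedge_{\alpha\in A}\ord_\alpha$. So the spectral sequence degenerates on the second page, and our class survives. \qed

Part (iv) of Theorem \ref{basic} rests on the following property of root systems.

\begin{Lemma}\label{coxeter}
Let $\Delta$ be a basis of an irreducible reduced root system with Weyl group $W$. Write real combinations of coroots as $x=\sum_{\alpha\in\Delta}x(\alpha)\alpha^\vee$. For $x\neq0$ there are an element $y\in Wx$ and a numbering $\alpha_1,\ldots,\alpha_r$ of $\Delta$ such that all coordinates of $y$ are positive and no coordinate of $s_{\alpha_r}\cdots s_{\alpha_1}y$ is positive.
\end{Lemma}

\proof Colour the Dynkin diagram by $\Z/2$ so that neighbours have different colours. For $k\in\Z$ let $c_k$ be the product of the simple reflections of colour $k$. If $h$ is the Coxeter number, then any product of $h$ consecutive $c_k$ is a reduced expression of the longest element $w_0$ (\cite{Bo} V \S6, Exercise 2).

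Let $x_0\in Wx$ be dominant, and define $x_k$ for all $k\in\Z$ by $x_k=c_kx_{k-1}$. For $\alpha$ of colour $k$ put $F(\alpha,k)=x_k(\alpha)=x_{k+1}(\alpha)$. Then
\begin{equation}\label{mesh}
F(\alpha,k)+F(\alpha,k+2)=\sum_{\beta\text{ neighbour of }\alpha}|\langle\alpha,\beta^\vee\rangle|\,F(\beta,k+1).
\end{equation}
Since the expression is reduced, $F(\alpha,k)$ is non-increasing in $k$ for $-1\leq k\leq h$. It is positive for $k\in\{-1,0\}$ and negative for $k\in\{h-1,h\}$.

We claim that there are no neighbours $\alpha,\beta$ and no $k$ with $-1\leq k\leq h-1$ such that
\begin{equation}\label{bad}
F(\alpha,k)\leq0<F(\beta,k+1).
\end{equation}
Assume the contrary. Then $1\leq k\leq h-3$. Put $\delta=F(\beta,k+1)-F(\alpha,k)>0$.

First suppose that the system is simply laced, and remove the edge between $\alpha$ and $\beta$. Assume that the component of $\alpha$ is a path $\alpha=\gamma_1,\ldots,\gamma_m$ with $m\leq h-k-1$. Put $g_i=F(\gamma_i,k+i-1)$ and $g_{m+1}=0$. By (\ref{mesh}) and induction on $i$ we have $F(\gamma_i,k+i+1)=g_{i+1}+\delta$. Monotonicity gives $g_{i+1}<g_i$. So $0=g_{m+1}<g_1\leq0$, which is absurd.

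Assume instead that the component of $\beta$ is a path $\beta=\gamma_1,\ldots,\gamma_m$ with $m\leq k+1$. Put $g_i=F(\gamma_i,k+2-i)$ and $g_{m+1}=0$. In the same way we find $F(\gamma_i,k-i)=g_{i+1}-\delta$, hence $g_{i+1}>g_i$. So $0=g_{m+1}>g_1>0$, which is again absurd.

In type $A$ the two components have $h-1$ nodes in total, so one of these two cases applies. In types $D$ and $E$, one of them applies to each edge which cuts off an arm with at most two nodes. This includes every edge with an end that is moved by the opposition involution $\gamma\mapsto\gamma^\ast$. It remains to treat the case where the type is not $A$ and $\alpha^\ast=\alpha$, $\beta^\ast=\beta$.

In this case $h$ is even and the involution preserves the colours. Put $\overline F(\gamma,j)=F(\gamma,j)+F(\gamma^\ast,j)$. For $2\leq j\leq h-2$ we have
\begin{equation}\label{half}
\overline F(\gamma,j)\geq0\ \text{ if }j<h/2,\qquad\overline F(\gamma,j)\leq0\ \text{ if }j\geq h/2 .
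\end{equation}
To see this, we may assume by linearity that $x_0$ is a fundamental coweight. It is then fixed by $c_1$ or by $c_0$, so $F$ is invariant under $j\mapsto-j$ or under $j\mapsto-2-j$. Since $x_{j+h}=w_0x_j$, the function $\overline F$ changes sign under $j\mapsto h-j$ or under $j\mapsto h-2-j$. Monotonicity now gives (\ref{half}).

By (\ref{bad}) and (\ref{half}) we have $k+1<h/2$. As $\alpha^\ast=\alpha$, it follows from (\ref{half}) that the right hand side of (\ref{mesh}) is positive. But the left hand side is at most $2F(\alpha,k)\leq0$. This contradiction proves the claim.

Let $k_\alpha\geq1$ be minimal with $F(\alpha,k_\alpha)\leq0$. By the claim, $|k_\alpha-k_\beta|=1$ for neighbours. Consider any family of integers $j_\alpha$ of the right parities with $|j_\alpha-j_\beta|=1$ for neighbours, and attach to it the vector with coordinates $F(\alpha,j_\alpha)$. By (\ref{mesh}), raising a local minimum $j_\alpha$ by $2$ applies $s_\alpha$ to this vector. Any two families are connected by such moves and their inverses, so all these vectors lie in $Wx$. We take for $y$ the vector attached to $(k_\alpha-2)_\alpha$, and we number $\Delta$ by increasing $k_\alpha$. \qed

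\noindent{\bf Proof of Theorem \ref{basic}:} Let $w'=s_aw<w$. If $I_w=I_{w'}$, then $C_w=C_{w'}$. The first two arrows defining $\beta_{w,a}$ are then consecutive arrows of a distinguished triangle, so $\beta_{w,a}=0$. If $w\to w'$ is a jump with label $\alpha$, then $\beta_{w,a}$ equals $\beta_{K,K\cup\{\alpha\}}$ with $K=\Delta\setminus I_w$, up to a universal sign. Part (i) now follows from Lemma \ref{nonzero} and (b).

For (ii) take $e_w=\beta_{\Delta\setminus I_w,\Delta\setminus I}$, multiplied by $(-1)^{l(w)}$ if the universal sign is negative. The assertion follows from (b), Lemma \ref{nonzero} and (\ref{product}).

By (\ref{product}), the component of $\pm N^k$ from $w$ to $w''$ is $\beta_{\Delta\setminus I_w,\Delta\setminus I_{w''}}$ times the number of chains of $k$ jumps from $w$ to $w''$. This gives the first statement of (iii). For the longest element $w$ of $W^\mu$ we have $I_w=\Delta$, since $\Fl^{wa}_b\neq\emptyset$. For $w=1$ we have $I_w=\Delta$ if and only if $\Fl^{wa}_b=\Fl$, and then there are no jumps. Otherwise a jump occurs along any reduced expression of the longest element of $W^\mu$. This proves (iii).

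In (iv) we have $\Pi=\Delta$ and $\nu=0$. A root $\alpha$ lies in $I_w$ if and only if the coefficient of $\alpha^\vee$ in $w\mu$ is at most $0$. The labels in a chain of jumps are distinct and belong to factors on which $\mu$ is non-trivial. Hence $N^{r+1}=0$. The reflection $s_\alpha$ changes only the coefficient of $\alpha^\vee$. So the sequence of reflections in Lemma \ref{coxeter}, read backwards, is a chain of jumps. Concatenating these chains over the simple factors gives a chain of length $r$. Therefore $N^r\neq0$. \qed

\end{document}
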